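\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}
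\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Fr}{Fr}

\title{Spherical twist groups of quivers with potential: torsion-freeness and linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spherical twist group of the 3-Calabi-Yau category attached to a quiver with potential in characteristic zero. We prove that this group is torsion-free, and that its cyclic subgroups are undistorted, whenever the potential is Jacobi-finite or weighted homogeneous. The proof uses reduction modulo large primes and the Frobenius on Hochschild homology with coefficients. As an application, in the Jacobi-finite case every non-trivial product of spherical twists moves every stability condition by at least $1/(2c)$, where $c$ is the Loewy length of the Jacobian algebra.
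\end{abstract}

\keywords{Spherical twists, quivers with potential, Calabi-Yau categories, Hochschild homology, stability conditions}

\maketitle

\section{Introduction}

A quiver with potential $(Q,W)$, in the sense of Derksen-Weyman-Zelevinsky \cite{DWZ}, determines a complete Ginzburg dg algebra $\hG$ \cite{G} and a 3-Calabi-Yau category $\D_{fd}(\hG)$ \cite{K2}. The simple modules are spherical objects, and their twists \cite{ST} generate the \emph{spherical twist group} $\ST(Q,W)$. This group records the monodromy of Keller-Yang's mutation equivalences \cite{KY}, and it acts on Bridgeland's space of stability conditions \cite{B}. A guiding idea in the subject is that it should behave like a braid group.

This has been confirmed for special quivers by computing the group. In Dynkin type it is the Artin group, by work of Khovanov-Seidel \cite{KS}, Seidel-Thomas \cite{ST} and Qiu-Woolf \cite{QW}; see Brav-Thomas \cite{BT} for the 2-Calabi-Yau case. For a triangulated marked surface without punctures, Buan-Qiu-Zhou \cite{BQZ} proved that it acts faithfully on the principal component of the stability space. Together with Qiu's theorem \cite{Q}, this embeds it in a surface braid group.

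Beyond such families, even torsion is hard to rule out. One might hope to use a free action on a contractible stability space, but Chen-Huang-Qiu-Yu \cite{CHQY1,CHQY2} showed that contractibility fails already for surfaces. The recent proof of the $K(\pi,1)$ conjecture \cite{O} shows that Artin groups are torsion-free, but this property does not pass to quotients, and for a general quiver no presentation of the twist group is available. We give an argument which needs neither a presentation nor a geometric model.

\begin{thmx}[see Corollaries~\ref{cor:tf} and~\ref{cor:groups}]\label{thma}
Let $(Q,W)$ be a quiver with potential over a field of characteristic zero, which is Jacobi-finite or weighted homogeneous. Then $\ST(Q,W)$ is torsion-free and all its cyclic subgroups are undistorted.
\end{thmx}

No non-degeneracy or tameness is assumed. The first hypothesis covers all the quivers with potential underlying Amiot's Hom-finite cluster categories \cite{A}. The second covers many Jacobi-infinite examples, such as loop-free McKay quivers of finite subgroups of $\mathrm{SL}_3$.

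Theorem~\ref{thma} comes from a quantitative statement. Let $S$ be the direct sum of the simple modules. For an auto-equivalence $\phi$, let $\|\phi\|$ be the largest $|i|$ with $H^i(\phi S)\neq0$.

\begin{thmx}[Theorems~\ref{thm:main} and~\ref{thm:stab}]\label{thmb}
Let $(Q,W)$ be Jacobi-finite over a field of characteristic zero, and let $c$ be the Loewy length of its Jacobian algebra. Let $\phi$ be a product of twists and inverse twists along arbitrary spherical objects of $\D_{fd}(\hG)$. If $\phi$ is not isomorphic to the identity, then
\[
\|\phi^n\|\geq\frac{n}{2c}\qquad\text{and}\qquad d(\sigma,\phi\sigma)\geq\frac1{2c}
\]
for all $n\geq1$ and all stability conditions $\sigma$, where $d$ is Bridgeland's distance between slicings.
\end{thmx}

Thus the faithful action of \cite{BQZ} is strengthened to a uniform lower bound on displacement, for every Jacobi-finite quiver with potential. We do not treat positive characteristic, nor potentials which are neither Jacobi-finite nor weighted homogeneous.

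Here is the idea. A product of twists is given by a bimodule $M$ which agrees with the diagonal bimodule modulo finite-dimensional ones. It is trivial once certain obstruction classes vanish. In characteristic $p$, a Frobenius map transfers these obstructions injectively from $M$ to $M^{\otimes p}$. There they involve only paths of length at least $p$, and we show that this kills them unless $M^{\otimes p}$ has size comparable to $p$.

The overall strategy is that of the Deligne-Illusie-Raynaud proof of Kodaira vanishing \cite{DI}. The non-commutative Frobenius is due to Kaledin \cite{Ka}. For bimodules it was developed by Lipshitz-Treumann \cite{LT}, Lawson \cite{La} and Krause-McCandless-Nikolaus \cite{KMN}; see also Mathew \cite{Ma}. Sections~\ref{ss:cyclic} and~\ref{ss:frob} adapt their work. In particular, the reduction to one universal class in Construction~\ref{con:fr} is an idea from \cite{LT}. Related localization theorems in Floer theory were proved by Seidel \cite{Se} and Shelukhin-Zhao \cite{SZ}.

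Section~2 contains the background and defines the obstruction. Section~3 gives a vanishing criterion in positive characteristic. We prove the growth estimates in Section~4, and apply them to stability conditions and to group theory in Section~5.

Throughout, gradings are cohomological, modules are right modules unless stated otherwise, and $D=\Hom_\kk(-,\kk)$. We write $\D^{\leq r}$ and $\D^{\geq r}$ for the objects with cohomology in the indicated degrees. An unadorned $\otimes$ is the derived tensor product over the dg algebra at hand.

\section{Preliminaries}

\subsection{Quivers with potential and Ginzburg dg algebras}\label{ss:qp}
Let $\kk$ be a field and $Q$ a finite quiver without loops. Let $W$ be a possibly infinite linear combination of cycles of length at least $3$. Put $R=\bigoplus_{i\in Q_0}\kk e_i$. Let $V$ be the graded $R$-bimodule spanned by
\begin{itemize}
\item the arrows $a$ of $Q$, in degree $0$;
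\item the reversed arrows $a^*$, in degree $-1$;
\item one loop $t_i$ at each vertex $i$, in degree $-2$.
\end{itemize}
Then $\hG$ is the completed tensor algebra of $V$ over $R$, with differential $\dd a=0$, $\dd a^*=\partial_aW$ and $\dd\sum t_i=\sum[a,a^*]$. The category $\D_{fd}(\hG)$ of dg modules with finite-dimensional total cohomology is generated by the simples $S_i$. We consider two classes of potentials.

We call $W$ \emph{Jacobi-finite} if the Jacobian algebra $H^0(\hG)$ is finite-dimensional. Its Loewy length is the least $c$ such that all paths of length $c$ vanish in it. By \cite[Proposition~4.10]{DWZ}, changing $W$ by an element of the square of the Jacobian ideal does not change its right-equivalence class. So we may delete all terms of length at least $2c$.

We call $W$ \emph{weighted homogeneous} if the arrows have positive integer weights for which all terms of $W$ have the same weight $\omega$. Give weight $1$ to the arrows not occurring in $W$, and take $\omega=2$ if $W=0$. Put $\mathrm{wt}(a^*)=\omega-\mathrm{wt}(a)$ and $\mathrm{wt}(t_i)=\omega$. Then $\dd$ preserves weights, and the weights of $V$ lie in $[1,\omega]$.

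In both cases we may assume that $W$ is a finite sum, and we do so from now on. Let $\Gamma=T_RV$ be the \emph{non-complete} Ginzburg dg algebra, and let $I$ be the ideal generated by $V$. Each power $I^m$ is a dg ideal, which is cofibrant and perfect as a left and as a right module. The resolution $0\to e_iI\to e_i\Gamma\to S_i\to0$ shows that $S_i\otimes\hG\cong S_i$. Hence restriction identifies $\D_{fd}(\hG)$ with the thick subcategory $\D_0\subset\D(\Gamma)$ generated by the $S_i$.

In the Jacobi-finite case we will use only the following consequence of the hypothesis.
\begin{itemize}
\item[$(\mathrm J_c)$] For each path $w$ of length $c$ in $Q$ there is $z_w\in\Gamma^{-1}$, with the same endpoints as $w$, such that $\dd z_w-w\in I^{c+1}$.
\end{itemize}

\subsection{Hochschild homology}
Let $\Omega$ be the kernel of the multiplication $\Gamma\otimes_R\Gamma\to\Gamma$. As a graded bimodule it is $\Gamma\otimes_RV\otimes_R\Gamma$. Thus
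\[
P=\Cone(\Omega\to\Gamma\otimes_R\Gamma)
\]
is a cofibrant resolution of $\Gamma$ over $\Gamma^e=\Gamma^{op}\otimes_\kk\Gamma$, with finitely many generators, in degrees $-3,\dots,0$. For a dg bimodule $M$, put
\[
C(M)=M\otimes_{\Gamma^e}P,\qquad h^i(M)=H^iC(M).
\]
So $h^i(M)$ is the Hochschild homology group $HH_{-i}(\Gamma,M)$. We have
\begin{equation}\label{eq:amp}
M\in\D^{\leq r}\Rightarrow C(M)\in\D^{\leq r},\qquad M\in\D^{\geq r}\Rightarrow C(M)\in\D^{\geq r-3}.
\end{equation}
Writing $\Gamma^!=\Hom_{\Gamma^e}(P,\Gamma^e)$, there is a natural isomorphism
\begin{equation}\label{eq:yoneda}
h^i(M)\cong\Hom_{\D(\Gamma^e)}(\Gamma^!,M[i]).
\end{equation}
By \cite[Theorem~6.3]{K2}, over any field we have $\Gamma^!\cong\Gamma[-3]$. Consequently
\begin{equation}\label{eq:cy}
\RHom_\Gamma(Y,\Gamma)\cong DY[-3]
\end{equation}
for every left or right dg module $Y$ with finite-dimensional total cohomology \cite[Lemma~4.1]{K1}.

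\subsection{Compactly supported bimodules}\label{ss:cs}
A bimodule is \emph{finite} (resp.\ \emph{torsion}) if it lies in the thick (resp.\ localizing) subcategory of $\D(\Gamma^e)$ generated by the simple bimodules $DS_i\otimes_\kk S_j$. Finite bimodules are perfect, and are iterated extensions of shifted simple bimodules. They are closed under $\otimes$ and, by \eqref{eq:cy}, under $\RHom_\Gamma(-,\Gamma)$.

\begin{definition}
An invertible bimodule $M$ is \emph{compactly supported} if it is isomorphic to $\Gamma$ modulo finite bimodules, that is, if there are morphisms $\Gamma\leftarrow Z\to M$ with finite cones.
\end{definition}

By the closure properties above, the isomorphism classes of such bimodules form a group $\G(\Gamma)$. Each $M\in\G(\Gamma)$ gives an auto-equivalence $-\otimes M$ of $\D_0$. Tensoring with $M$ on either side preserves finite and torsion bimodules. We write $M^n=M^{\otimes n}$ and $\|M\|=\|-\otimes M\|$.

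We have $\|M\|\leq a$ if and only if $-\otimes M$ sends $\D_0^{\leq0}$ into $\D_0^{\leq a}$ and $\D_0^{\geq0}$ into $\D_0^{\geq-a}$. By composing and by taking orthogonals, we get
\begin{equation}\label{eq:norm}
\|M\otimes M'\|\leq\|M\|+\|M'\|,\qquad\|M^{-1}\|=\|M\|.
\end{equation}

An object $X\in\D_0$ is \emph{spherical} if $\RHom(X,X)\cong\kk\oplus\kk[-3]$. Its twist is the functor $-\otimes T_X$, where
\[
T_X=\Cone\bigl(\RHom_\Gamma(X,\Gamma)\otimes_\kk X\to\Gamma\bigr).
\]
This is an auto-equivalence of $\D(\Gamma)$, by \eqref{eq:cy} and \cite[Theorem~5.1]{AL} (cf.\ \cite{ST}). Hence $T_X\in\G(\Gamma)$. The group $\ST(Q,W)\subset\Aut\D_0$ is generated by the twists of the $S_i$.

We compare $M$ with $\Gamma$ by localizing away from the simples, as for the cluster category \cite{A} and the dg Leavitt algebra \cite{CW}. Using homomorphisms of right modules, define bimodules $L$ and $\Theta$ by
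\[
L=\varinjlim_m\Hom_\Gamma(I^m,\Gamma),\qquad \Theta\to\Gamma\xrightarrow{\ \lambda\ }L\to\Theta[1].
\]

\begin{lemma}\label{lem:L}
The bimodule $\Theta$ is a sequential homotopy colimit of finite bimodules in $\D^{\geq3}$. Moreover, $K\otimes L=0=L\otimes K$ for every torsion bimodule $K$.
\end{lemma}
\begin{proof}
The bimodule $\Theta$ is the homotopy colimit of the $\RHom_\Gamma(\Gamma/I^m,\Gamma)$, so the first claim follows from \eqref{eq:cy}.

If $Y$ is a simple right module, then $Y\otimes L=\varinjlim\Hom_\Gamma(I^m,Y)$. All transition maps are zero, so $Y\otimes L=0$. If $X$ is a simple left module, then by the first claim $L\otimes X$ lies in the localizing subcategory generated by the simple left modules. For any such simple $X'$, \eqref{eq:cy} gives
\[
\RHom(X',L\otimes X)\cong DX'[-3]\otimes L\otimes X=0.
\]
Hence $L\otimes X=0$. The second claim follows.
\end{proof}

A \emph{trivialization} of $M\in\G(\Gamma)$ is a morphism $\eta\colon M\to L$ with torsion cone. One exists, namely $M\to L\otimes M\cong L\otimes Z\cong L$. For every trivialization and every $n\geq1$ we have
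\begin{equation}\label{eq:cone}
\Cone(\eta^{\otimes n}\colon M^n\to L^{\otimes n})\cong\Theta\otimes M^n[1]\in\D^{\geq2-\|M^n\|}.
\end{equation}
Indeed, $L\otimes\eta^{\otimes n}$ is a composition of isomorphisms by Lemma~\ref{lem:L}. So the cone is unchanged by $\Theta\otimes-$, and this functor kills $L^{\otimes n}$.

\begin{definition}
The \emph{obstruction} of a trivialization $\eta$ is the composition
\[
\delta_\eta\colon\Gamma\xrightarrow{\ \lambda\ }L\to\Cone(\eta).
\]
We call $M$ \emph{unobstructed} if $\delta_\eta=0$ for every trivialization $\eta$ of $M$.
\end{definition}

\begin{lemma}\label{lem:trivial}
If $M$ and $M^{-1}$ are unobstructed, then $M\cong\Gamma$. In particular, $\|M\|=0$ implies $M\cong\Gamma$.
\end{lemma}
\begin{proof}
Choose a trivialization $\eta$ of $M$. There is $u\colon\Gamma\to M$ with $\eta u=\lambda$, and its cone is torsion. Then $u'=M^{-1}\otimes u\colon M^{-1}\to\Gamma$ has torsion cone, so $\lambda u'$ is a trivialization of $M^{-1}$. Hence there is $v\colon\Gamma\to M^{-1}$ with $\lambda u'v=\lambda$.

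Since $\Gamma\in\D^{\leq0}$ and $\Theta\in\D^{\geq3}$, we have $\Hom_{\D(\Gamma^e)}(\Gamma,\Theta)=0$. Therefore $u'v=\mathrm{id}$. Tensoring this splitting with $M$ gives $\Gamma\cong M\oplus K$ with $K$ torsion. As $K\cong\Theta\otimes K$, the idempotent $\Gamma\to K\to\Gamma$ factors through $\Theta$. So it vanishes, and $K=0$.

If $\|M\|=0$, then $M$ and $M^{-1}$ are unobstructed by \eqref{eq:norm} and \eqref{eq:cone}.
\end{proof}

In particular, $M\in\G(\Gamma)$ is trivial if and only if $-\otimes M$ is isomorphic to the identity of $\D_0$.

When $W$ is weighted homogeneous, this subsection applies without change to weight-graded bimodules. It gives a group $\G^{gr}(\Gamma)$ containing the $T_{S_i}$. Place $S$ in weight $0$. For $M\in\G^{gr}(\Gamma)$, let $|M|$ be the largest absolute value of a weight in $H^*(S\otimes M)\oplus H^*(S\otimes M^{-1})$. Then $|\cdot|$ also satisfies \eqref{eq:norm}. Since $\Gamma$ is a perfect bimodule, a graded obstruction vanishes as soon as it vanishes after forgetting the weights.

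\section{The Frobenius on Hochschild homology}\label{sec:frob}

In this section $\kk$ is a finite field of odd characteristic $p$, and $\mu$ is the cyclic group of order $p$.

\subsection{Cyclic tensor powers}\label{ss:cyclic}
For a dg bimodule $M$, let $C_p(M)$ be the tensor product over $\Gamma$ of $p$ copies of $M\otimes_\Gamma P$ arranged in a circle. As a graded space, it is the circular tensor product over $R$ of $p$ copies of $M\otimes_R(R\oplus V[1])$. Rotation makes it a complex of $\kk\mu$-modules. We obtain a functor
\[
C_p\colon\D(\Gamma^e)\to\D(\kk\mu).
\]
Collapsing $p-1$ copies of $P$ along $P\to\Gamma$ shows that the underlying complex of $C_p(M)$ is quasi-isomorphic to $C(M^{\otimes p})$.

The Tate construction $(-)^{t\mu}$ is the cone of the norm map from homotopy orbits to homotopy fixed points. It is exact and kills induced complexes. Put
\[
\Phi^*(M)=H^*\bigl(C_p(M)^{t\mu}\bigr).
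\]
This is a graded module over $\hH=H^*(\kk^{t\mu})$, which is one-dimensional in every degree.

A short exact sequence $0\to M'\to M\to M''\to0$ filters $C_p(M)$ by the number of factors in $M'$. The extreme subquotients are $C_p(M')$ and $C_p(M'')$, and the others are induced. Hence $M\mapsto C_p(M)^{t\mu}$ is an exact functor, as in \cite[Proposition~III.1.1]{NS}, and $\Phi^*$ is cohomological. A scalar $a\in\kk$, viewed as an endomorphism of $M$, acts on $\Phi^*(M)$ by $a^p$.

\subsection{The Frobenius map}\label{ss:frob}
We use two facts about topological Hochschild homology. The first is B\"okstedt's computation $\pi_1\THH(\ZZ)=\pi_2\THH(\ZZ)=0$ \cite{Bo}. The second is the following.

\begin{theorem}[{\cite[Theorem~D]{KMN}, \cite{La}}]\label{thm:thh}
For a ring spectrum $A$ and an $A$-bimodule $M$, there is a natural map
\[
\THH(A,M)\to\THH(A,M^{\otimes_Ap})^{t\mu},
\]
where $\mu$ acts by rotating the $p$-fold cyclic bar construction. In each simplicial degree it is given by the Tate diagonal. In particular, it sends the class of $x\in\pi_0M$ to the class of $x^{\otimes p}$.
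\end{theorem}

Take $A=\Gamma$ and pass from tensor products of spectra to tensor products over $\kk$. The bar resolution and $P$ are both cofibrant resolutions of $\Gamma$, so they give equivariantly quasi-isomorphic circular tensor products. We obtain natural maps
\[
h^0(M)\xleftarrow{\ \gamma\ }\pi_0\THH(\Gamma,M)\xrightarrow{\ \psi\ }\Phi^0(M).
\]
Let $\iota\in h^0(\Gamma^!)$ correspond to the identity under \eqref{eq:yoneda}.

\begin{lemma}\label{lem:lift}
There is $\tilde\iota\in\pi_0\THH(\Gamma,\Gamma^!)$ with $\gamma(\tilde\iota)=\iota$.
\end{lemma}
\begin{proof}
Choose a finite \'etale $\ZZ_{(p)}$-algebra $\mathcal O$ with $\mathcal O/p=\kk$. Lift the coefficients of $W$ to $\mathcal O$, and let $A$ be the resulting Ginzburg dg algebra over $\mathcal O$. The bimodule $\Gamma^!$ and the class $\iota$ are the reductions of the corresponding $A^!$ and $\iota_A$. Hochschild homology over $\mathcal O$ agrees with Hochschild homology over $\ZZ$, because $\mathcal O$ is \'etale over $\ZZ_{(p)}$. So it suffices to show that
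\[
\THH(A,A^!)\to\THH(A,A^!)\otimes_{\THH(\ZZ)}\ZZ\simeq HH(A/\ZZ,A^!)
\]
is surjective on $\pi_0$.

Since $A^!\in\D^{\leq3}$, the spectrum $\THH(A,A^!)$ has homotopy in degrees $\geq-3$. The fibre of $\THH(\ZZ)\to\ZZ$ has homotopy in degrees $\geq3$. Hence the fibre of the displayed map has $\pi_{-1}=0$.
\end{proof}

\begin{construction}\label{con:fr}
Fix $\tilde\iota$ and put $\xi=\psi(\tilde\iota)\in\Phi^0(\Gamma^!)$. Regard $x\in h^i(M)$ as a morphism $\Gamma^!\to M[i]$, and define
\[
\Fr(x)=\Phi^0(x)(\xi)\in\Phi^0(M[i])\cong\Phi^i(M).
\]
This map is additive and $p$-semilinear. So it extends to an $\hH$-linear map
\[
\Fr_M\colon h^*(M)^{(1)}\otimes_\kk\hH\to\Phi^*(M),
\]
where $(1)$ denotes the Frobenius twist. By construction $\Fr_M$ commutes, up to sign, with bimodule morphisms of all degrees.
\end{construction}

If $M\in\D^{\leq0}$, then $\gamma$ is bijective, since both sides equal $H^0M/[H^0\Gamma,H^0M]$. By naturality, $\Fr=\psi\gamma^{-1}$ on $h^0(M)$. Thus Theorem~\ref{thm:thh} gives
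\begin{equation}\label{eq:power}
\Fr[x]=[x^{\otimes p}]\qquad\text{for } M\in\D^{\leq0}\text{ and }x\in H^0(M).
\end{equation}

\begin{proposition}\label{prop:cartier}
The map $\Fr_M$ is bijective if $M$ is a sequential homotopy colimit of finite bimodules which all lie in $\D^{\geq r}$ for some $r$.
\end{proposition}
\begin{proof}
First take $K=R\otimes_\kk S_j$, where $R=\Gamma/I$ is viewed as a left module. As $\dd V\subset I^2$, the complex $C(K)$ is $U=e_j(R\oplus V[1])$ with zero differential, and $C_p(K)=U^{\otimes_\kk p}$. Let $\{u_a\}$ be a homogeneous basis of $U$. Then $\Phi^*(K)$ is a free $\hH$-module on the classes $u_a^{\otimes p}$. So the source and target of $\Fr_K$ have the same finite dimension in each degree, and it suffices to prove injectivity.

Suppose that $\sum u_a\otimes g_a\neq0$ lies in the kernel. Choose $b$ with $g_b\neq0$ such that the degree $-s$ of $u_b$ is minimal. Since $U=S_j\otimes R$, we have $DU=\RHom(R,DS_j)$. So the coordinate function of $u_b$ defines a morphism $R\to DS_j[s]$ of left modules, and hence a morphism
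\[
K\to K'[s],\qquad K'=DS_j\otimes_\kk S_j.
\]
On $h^*$, this sends $u_b$ to a generator $e$ of $h^0(K')=\kk$. It kills the other $u_a$ of degree $-s$ by construction, and those of larger degree because $h^{>0}(K')=0$. Therefore $\Fr(e)g_b=0$. But by \eqref{eq:power}, $\Fr(e)$ is part of an $\hH$-basis of $\Phi^*(K')$. This is a contradiction.

Every simple bimodule is a summand of some such $K$. The five lemma now gives the claim for all finite bimodules.

Finally, let $M$ be the homotopy colimit of finite bimodules $K_m\in\D^{\geq r}$. The functors $C$ and $C_p$, and homotopy orbits, commute with sequential colimits. Homotopy fixed points commute with the colimit of the $C_p(K_m)$, because these complexes all lie in $\D^{\geq p(r-3)}$. So $\Fr_M$ is a colimit of bijections.
\end{proof}

\subsection{A vanishing criterion}
Give each generator in $V$ length $1$. Then $\Gamma$, $P$, $C(\Gamma)$ and $C_p(\Gamma)$ are graded by length as vector spaces, and their differentials do not decrease length. Write $F^m$ for the subcomplex of elements of length at least $m$.

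For a trivialization $\eta$ of $M\in\G(\Gamma)$, consider in $\D(\kk\mu)$ the composition
\[
\alpha_\eta\colon C_p(\Gamma)\xrightarrow{C_p(\lambda)}C_p(L)\to E_\eta:=\Cone\bigl(C_p(\eta)\bigr).
\]
By \eqref{eq:cone} and \eqref{eq:amp}, the underlying complex of $E_\eta$ is
\begin{equation}\label{eq:E}
E_\eta\cong C(\Theta\otimes M^p)[1]\in\D^{\geq-1-\|M^p\|}.
\end{equation}

\begin{proposition}\label{prop:criterion}
If the restriction of $\alpha_\eta$ to $F^pC_p(\Gamma)$ vanishes in $\D(\kk\mu)$, then $\delta_\eta=0$.
\end{proposition}
\begin{proof}
The complex $C_p(\Gamma)$ is the direct sum of $F^1C_p(\Gamma)$ and the span of the $e_i^{\otimes p}$. Rotation permutes its monomial basis up to sign, and a monomial fixed by rotation has length divisible by $p$. So for $0<m<p$, the quotient $F^m/F^{m+1}$ is a bounded complex of free $\kk\mu$-modules, and its Tate construction vanishes. By \eqref{eq:power}, the $\hH$-module $\Phi^*(\Gamma)$ is therefore generated by the $\Fr[e_i]$ and the classes coming from $F^pC_p(\Gamma)$.

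Put $N=\Cone(\eta)$ and $\delta=\delta_\eta$. By hypothesis, a class coming from $F^pC_p(\Gamma)$ maps to an element of $\Phi^*(L)$ which lifts to $\Phi^*(M)$. So it maps to zero in $\Phi^*(N)$. Hence the image of $\Phi^*(\delta)$ is generated by the $\Fr(\delta_*[e_i])$, and
\[
\operatorname{im}\Phi^*(\delta)\subset\Fr_N\bigl(h^0(N)^{(1)}\otimes_\kk\hH\bigr).
\]

Let $v\in h^{-3}(\Gamma)$ be the class of an isomorphism $\Gamma^!\to\Gamma[-3]$. Then $\Fr(\delta_*v)=\Phi^*(\delta)\Fr(v)$ lies in this image. By \eqref{eq:cone}, Lemma~\ref{lem:L} and Proposition~\ref{prop:cartier}, the map $\Fr_N$ is injective. As $\delta_*v$ lies in $h^{-3}(N)$, it must vanish. Under \eqref{eq:yoneda} this says $\delta[-3]\circ v=0$, so $\delta=0$.
\end{proof}

\section{Linear growth}

In this section we prove the main theorem. We first verify the criterion of Proposition~\ref{prop:criterion} when $M^p$ is small compared with $p$, and then reduce modulo large primes.

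\subsection{The statement}

\begin{theorem}\label{thm:main}
Let $\kk$ have characteristic zero.
\begin{enumerate}
\item Suppose that $W$ is Jacobi-finite, with Jacobian algebra of Loewy length $c$. Then every non-trivial $M\in\G(\Gamma)$ satisfies $\|M^n\|\geq n/(2c)$ for all $n\geq1$.
\item Suppose that $W$ is weighted homogeneous. Then every non-trivial $M\in\G^{gr}(\Gamma)$ satisfies $|M^n|\geq n$ for all $n\geq1$.
\end{enumerate}
\end{theorem}

\subsection{Estimates in positive characteristic}
In this subsection $\kk$ is again a finite field of odd characteristic $p$. The first lemma gives vanishing on very long paths, with no control on their length.

\begin{lemma}\label{lem:cont}
For every trivialization $\eta$ and all sufficiently large $q$, the morphism $\alpha_\eta$ factors through $C_p(\Gamma)/F^q$.
\end{lemma}
\begin{proof}
We claim that $\varinjlim_s\Hom_{\D(\Gamma^e)}(I^s,K[i])=0$ for all finite $K$ and all $i$. It suffices to take $K=DY'\otimes_\kk Y$ with $Y$ and $Y'$ simple. Then
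\[
\Hom_{\D(\Gamma^e)}(I^s,K[i])=\Hom_{\D(\Gamma)}(Y'\otimes I^s,Y[i]),
\]
and the maps $Y'\otimes I^{s+1}\to Y'\otimes I^s$ are zero. This proves the claim.

Since $\Gamma$ is a compact bimodule, $\delta_\eta$ factors through a finite bimodule. So it vanishes on $I^s$ for some $s$. This means that $I^s\to L$ factors through $\eta$. Applying $C_p$, we see that $\alpha_\eta$ vanishes on $C_p(I^s)$.

It remains to show that $F^qC_p(I^s)\to F^qC_p(\Gamma)$ is a quasi-isomorphism for $q>sp$. Consider the collapsing maps $C_p(I^s)\to C(I^{sp})$ and $C_p(\Gamma)\to C(\Gamma)$. Their cones are totalizations of bounded exact sequences of complexes, obtained by tensoring copies of $0\to\Omega\to\Gamma\otimes_R\Gamma\to\Gamma\to0$. The maps in these sequences preserve length. So the collapsing maps are quasi-isomorphisms on each $F^q$. For $q>sp$ we have $F^qC(I^{sp})=F^qC(\Gamma)$, which finishes the proof.
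\end{proof}

The next lemma is where Jacobi-finiteness enters. It says that long paths contribute only in very negative degrees, with a linear bound.

\begin{lemma}\label{lem:deep}
Assume $(\mathrm J_c)$, and let $j\geq1$ satisfy $p\geq c(2j+1)$. Then for every $q\geq p$, the map $F^pC_p(\Gamma)\to C_p(\Gamma)/F^q$ factors through a complex of $\kk\mu$-modules lying in $\D^{\leq-j}$.
\end{lemma}
\begin{proof}
For each path $w$ of length $c$ in $Q$, adjoin to $\Gamma$ a free generator $y_w$ of degree $-1$, parallel to $w$, with $\dd y_w=\dd z_w$. Call the resulting dg tensor algebra $\Gamma'$. The assignment $y_w\mapsto z_w$ defines a retraction $\rho\colon\Gamma'\to\Gamma$ of dg algebras.

Give $y_w$ length $c$. By $(\mathrm J_c)$, the differential of $\Gamma'$ does not decrease length. The inclusion $\Gamma\subset\Gamma'$ preserves length. As $z_w\in I$, the map $\rho$ sends elements of length at least $cq$ to elements of length at least $q$. The constructions of $P$, $C$ and $C_p$ are functorial for dg tensor algebras over $R$. So the map in the statement factors equivariantly as
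\[
F^pC_p(\Gamma)\to F^pC_p(\Gamma')/F^{cq}\xrightarrow{\ \rho\ }C_p(\Gamma)/F^q,
\]
where $C_p(\Gamma')$ is formed over $\Gamma'$. We show that the middle term lies in $\D^{\leq-j}$.

Let $A$ be the associated graded dg algebra of $\Gamma'$ for the length filtration. It has the same generators, with $\dd V=0$ and $\dd y_w=w$. The middle term has a finite filtration whose subquotients are quasi-isomorphic to the length $m$ summands $C(A)_m$, for $p\leq m<cq$. So it suffices to prove
\begin{equation}\label{eq:claim}
C(A)_m\in\D^{\leq-j}\qquad\text{for }m\geq c(2j+1).
\end{equation}

Let $\mathfrak a\subset A$ be the dg ideal spanned by the words of length at least $c$. As a graded right module, it is the direct sum of the projectives $xA$, where $x$ runs over the words in $\mathfrak a$ with no proper prefix in $\mathfrak a$. There are finitely many such $x$, each of length less than $2c$. Filtering by their degrees shows that $\mathfrak a$ is cofibrant as a right dg module. Hence $\mathfrak a^{\otimes j}\cong\mathfrak a^j$. Moreover, $\mathfrak a^j$ contains every word of length at least $2cj$.

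Every word of degree $0$ in $\mathfrak a$ is a boundary in $A$, so the composition $\mathfrak a\to A\to H^0(A)$ is zero. Thus $\mathfrak a\to A$ factors in $\D(A^e)$ through the truncation $\tau_{\leq-1}A$. Taking tensor powers, the inclusion $\mathfrak a^j\to A$ factors through
\[
(\tau_{\leq-1}A)^{\otimes j}\in\D^{\leq-j}.
\]
Therefore $C(\mathfrak a^j)\to C(A)$ is zero on $H^i$ for $i>-j$.

On the other hand, a monomial of $C(A)$ is a word of $A$ together with at most one further generator, whose length is at most $c$. So $C(\mathfrak a^j)_m=C(A)_m$ for $m\geq2cj+c$. This proves \eqref{eq:claim}.
\end{proof}

\begin{proposition}\label{prop:charp}
Each of the following conditions implies $M\cong\Gamma$.
\begin{enumerate}
\item The potential satisfies $(\mathrm J_c)$, $M\in\G(\Gamma)$ and $p\geq c(2\|M^p\|+5)$.
\item The potential is weighted homogeneous, $M\in\G^{gr}(\Gamma)$ and $p>|M^p|$.
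\end{enumerate}
\end{proposition}
\begin{proof}
Both conditions are unchanged when $M$ is replaced by $M^{-1}$. By Lemma~\ref{lem:trivial} and Proposition~\ref{prop:criterion}, it suffices to show that $\alpha_\eta$ vanishes on $F^pC_p(\Gamma)$ for every trivialization $\eta$ of $M$, taken to be graded in case (2).

(1) Put $j=\|M^p\|+2$. By Lemmas~\ref{lem:cont} and~\ref{lem:deep}, the restriction of $\alpha_\eta$ factors in $\D(\kk\mu)$ through an object of $\D^{\leq-j}$. By \eqref{eq:E}, its target lies in $\D^{\geq1-j}$. So it vanishes.

(2) For $S_i$ in weight $0$, the cohomology of $\RHom_\Gamma(S_i,\Gamma)$ is spanned by the class dual to $t_i$, which has weight $-\omega$. Since $\Gamma/I^m$ has non-negative weights, $H^*(\Theta)$ has weights at most $-\omega$. So $H^*(\Theta\otimes M^p)$ has weights at most $|M^p|-\omega$. The generators of $P$ have weights at most $\omega$. By \eqref{eq:E}, the weights of $H^*(E_\eta)$ are thus at most $|M^p|<p$. But $F^pC_p(\Gamma)$ has weights at least $p$, and $\alpha_\eta$ preserves weights. So the restriction vanishes.
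\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\kk$ have characteristic zero, and fix $M$ and $n$.

The field $\kk$ is the filtered union of the finitely generated subrings $B$ which contain the coefficients of $W$ and, in case (1), of the $z_w$. Let $\Gamma_B$ be the Ginzburg dg algebra over $B$. The category of perfect $\Gamma$-bimodules is the filtered colimit of the categories of perfect $\Gamma_B$-bimodules. So the following finite set of data is defined over some $B$:
\begin{itemize}
\item the bimodules $M^{\pm1}$ and isomorphisms $M\otimes M^{-1}\cong\Gamma\cong M^{-1}\otimes M$;
\item morphisms $\Gamma\leftarrow Z_\pm\to M^{\pm1}$, together with triangles expressing their cones as iterated extensions of shifted simple bimodules.
\end{itemize}
In case (2) we take all these data to be graded. By the second item, the complexes $S_B\otimes M_B^r$ are perfect over $B$. After inverting a non-zero element of $B$, we may assume that their cohomology is free over $B$ for $|r|\leq n$. It then commutes with base change.

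The ring $B$ is a finitely generated domain of characteristic zero. So for every sufficiently large prime $p$ it has a finite residue field of characteristic $p$. Over this field we obtain a potential which satisfies $(\mathrm J_c)$, resp.\ is weighted homogeneous, and a compactly supported bimodule $\bar M$. For $|r|\leq n$ we have $\|\bar M^r\|=\|M^r\|$, and in case (2) also $|\bar M^r|=|M^r|$.

Suppose in case (1) that $\|M^n\|<n/(2c)$. By \eqref{eq:norm},
\[
\|\bar M^p\|\leq\frac pn\|M^n\|+n\|M\|.
\]
So $p\geq c(2\|\bar M^p\|+5)$ when $p$ is large. Likewise, if $|M^n|<n$ in case (2), then $p>|\bar M^p|$ when $p$ is large. In either case $\bar M$ is trivial by Proposition~\ref{prop:charp}. Thus $\|M\|=\|\bar M\|=0$, and Lemma~\ref{lem:trivial}, applied over $\kk$, gives $M\cong\Gamma$. \qed

\begin{corollary}\label{cor:tf}
Let $\kk$ have characteristic zero. If $W$ is Jacobi-finite, then the subgroup of $\Aut\D_{fd}(\hG)$ generated by the twists of all spherical objects is torsion-free. If $W$ is weighted homogeneous, then $\ST(Q,W)$ is torsion-free.
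\end{corollary}
\begin{proof}
An element $\phi$ of the group has the form $-\otimes M$, with $M$ in $\G(\Gamma)$, resp.\ $\G^{gr}(\Gamma)$. If $\phi^n\cong\mathrm{id}$ for some $n\geq1$, then $\|M^n\|=0$. By Lemma~\ref{lem:trivial}, $M^n$ is trivial in $\G(\Gamma)$, resp.\ $\G^{gr}(\Gamma)$. By Theorem~\ref{thm:main}, $M$ is trivial.
\end{proof}

\begin{remark}
Part (1) of Theorem~\ref{thm:main} is a gap theorem for the upper and lower shifting numbers of Fan-Filip \cite{FF}. It fails without Jacobi-finiteness. On the local projective plane, tensoring with $\mathcal O(-3)$ is a product of three spherical twists \cite{BM}, and the norms $\|\cdot\|$ of its powers are bounded. This is why part (2) measures weights rather than degrees.
\end{remark}

\section{Applications}

In this section $\kk$ has characteristic zero.

\subsection{Stability conditions}
A stability condition $\sigma$ on $\D_0$ gives each non-zero object $Y$ a Harder-Narasimhan filtration \cite{B}. Let $\theta^+_\sigma(Y)$ and $\theta^-_\sigma(Y)$ be the largest and smallest phases of its factors. If $\Hom(Y,Y')\neq0$, then $\theta^-_\sigma(Y)\leq\theta^+_\sigma(Y')$. Put
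\[
d(\sigma,\sigma')=\sup_{Y\neq0}\ \max_\pm\ \bigl|\theta^\pm_\sigma(Y)-\theta^\pm_{\sigma'}(Y)\bigr|.
\]
This satisfies the triangle inequality and is invariant under auto-equivalences. It is bounded above by Bridgeland's invariant metric, which defines the topology of $\Stab\D_0$.

\begin{theorem}\label{thm:stab}
Let $W$ be Jacobi-finite, with Jacobian algebra of Loewy length $c$. Let $\phi=-\otimes M$ for a non-trivial $M\in\G(\Gamma)$. Then $d(\sigma,\phi\sigma)\geq1/(2c)$ for every stability condition $\sigma$. In particular, $\ST(Q,W)$ acts freely on $\Stab\D_0$, and the map to the quotient is a covering.
\end{theorem}
\begin{proof}
Put $\epsilon=d(\sigma,\phi\sigma)$, which we may assume to be finite. Choose $b$ such that all $\sigma$-phases of all the $S_i$ lie in $[-b,b]$. Then the phases of $Y=\phi^n(S)$ lie in $[-b-n\epsilon,b+n\epsilon]$.

If $H^r(Y)$ is the top non-zero cohomology of $Y$, there is a non-zero morphism $Y\to S_i[-r]$ for some $i$. Hence $-b-n\epsilon\leq b-r$. If $H^r(Y)$ is the bottom one, there is a non-zero morphism $S_i[-r]\to Y$, and so $-b-r\leq b+n\epsilon$. Together with Theorem~\ref{thm:main}, this gives
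\[
\frac n{2c}\leq\|\phi^n\|\leq n\epsilon+2b
\]
for all $n$. Thus $\epsilon\geq1/(2c)$. It follows that the translates of any open ball of radius $1/(4c)$ are pairwise disjoint.
\end{proof}

This completes the proof of Theorem~\ref{thmb}. It applies in particular to the category of a decorated marked surface studied in \cite{BQZ}, since the Jacobian algebra of a triangulation of such a surface is finite-dimensional.

\subsection{Subgroups of twist groups}
We finish with consequences of the kind familiar from translation numbers in biautomatic groups \cite{GS}.

\begin{corollary}\label{cor:groups}
Let $W$ be Jacobi-finite or weighted homogeneous, and let $G=\ST(Q,W)$.
\begin{enumerate}
\item There is $\kappa>0$ such that, for all $\phi\neq1$ in $G$ and all $n\geq1$, the word length of $\phi^n$ in the twists of the simples is at least $\kappa n$.
\item A non-trivial element of $G$ is an $n$-th power for only finitely many $n$.
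\item If $\phi\neq1$ and $\phi^m$ is conjugate to $\phi^n$, then $|m|=|n|$.
\item Every nilpotent subgroup of $G$ is abelian.
\item For $r\geq3$, every homomorphism from a finite index subgroup of $\mathrm{SL}_r(\ZZ)$ to $G$ is trivial.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:trivial}, each element of $G$ comes from a unique element of $\G(\Gamma)$, resp.\ $\G^{gr}(\Gamma)$. Let $\nu$ be $2c\|\cdot\|$, resp.\ $|\cdot|$. It is symmetric and subadditive, and Theorem~\ref{thm:main} gives $\nu(\phi^n)\geq n$ for $\phi\neq1$. As $\nu$ is bounded by a constant multiple of the word length, (1) follows. So does (2).

The limit $\tau(\phi)=\lim\nu(\phi^n)/n$ is conjugation invariant and satisfies $\tau(\phi^n)=|n|\tau(\phi)$. It is at least $1$ for $\phi\neq1$. This gives (3).

A non-abelian nilpotent group contains elements $a,b$ whose commutator $z\neq1$ commutes with both. Then $z^{n^2}=[a^n,b^n]$, so $n^2\leq2n(\nu(a)+\nu(b))$ for all $n$. This is impossible, which proves (4).

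For (5), choose $m\geq1$ such that the subgroup contains the $m$-th powers of all elementary matrices $e_{ij}$. Each $e_{ij}^{m^2}$ is a commutator in a nilpotent subgroup, so it lies in the kernel by (4). These elements generate a subgroup of finite index \cite{T}. So the image is finite, and it is trivial by Corollary~\ref{cor:tf}.
\end{proof}

\end{document}
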